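\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation_remark}{Notation remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\CT}{\mathcal{T}_s}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sgn}{sgn}

\title{Excess of determinantal point processes with de Branges kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
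\maketitle

\begin{abstract}
Almost every configuration of a determinantal point process with a reproducing kernel is a uniqueness set for the corresponding space. We determine how many particles may be deleted without losing this property. For a de Branges kernel that is regular at infinity and has intensity of order $|t|^{\rho-1}$, this number is almost surely $\lfloor(\rho+1)/2\rfloor$. In particular, the Bessel process gives a complete and minimal system, while the Airy process and all confluent hypergeometric processes have excess one. Every non-negative integer occurs as an excess. The case of the sine kernel is a theorem of Bufetov, for which we obtain a new proof.
\end{abstract}

\section{Introduction}

Let $A$ and $B$ be entire functions, real on the real line, and consider the kernel
\begin{equation}\label{eq:K}
K(z,\zeta)=\frac{B(z)A(\bar\zeta)-A(z)B(\bar\zeta)}{\pi(z-\bar\zeta)}.
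\end{equation}
Assume that $K(z,z)>0$ for all $z\in\C$. Then $K$ is the reproducing kernel of the de Branges space $\cH$ generated by $E=A-iB$, see~\cite{dB}. Assume also that $\cH$ is isometrically embedded in $L_2(w)=L_2(\R,w(t)dt)$ for a locally integrable weight $w\ge0$. The kernel then defines a locally trace-class orthogonal projection in $L_2(w)$, and hence a determinantal point process $\PP_K$ (see~\cite{So00}) with intensity
\[
\lambda(t)=K(t,t)w(t).
\]
The sine, Airy, Bessel and confluent hypergeometric processes all have this form.

A set is a \emph{uniqueness set} for $\cH$ if no non-zero function in $\cH$ vanishes on it, that is, if the reproducing kernels at its points are complete. Bufetov, Qiu and Shamov~\cite{BQS} proved the conjecture of Lyons and Peres that almost every configuration $X$ is a uniqueness set. The next question is whether this system of kernels is minimal. We say that $X$ has \emph{excess} $k$ if deleting any $k$ particles leaves a uniqueness set and deleting any $k+1$ particles does not. The kernels that remain after deleting $k$ particles are then complete and minimal. Bufetov~\cite{B19} proved that the sine process has excess one. He also showed that the excess is at most one for the other three processes named above. To our knowledge, its value for them has remained open. We answer the question for the following class of kernels.

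Let $\rho>0$. We call $K$ \emph{regular of order $\rho$} if, for some $\varepsilon>0$, it is of one of two types.
\begin{itemize}
\item \emph{Bulk type.} As $t\to\pm\infty$,
\[
w(A^2+B^2)=1+O(|t|^{-\varepsilon}),\qquad \lambda(t)\asymp|t|^{\rho-1}.
\]
\item \emph{Edge type.} The function $(A^2+B^2)w+\lambda$ is integrable on $\R_-$, and for some $c_0>0$, as $t\to+\infty$,
\begin{gather*}
w(t^{1/2}A^2+t^{-1/2}B^2)=1+O(t^{-\varepsilon}),\qquad
\lambda(t)=c_0t^{\rho-1}(1+O(t^{-\varepsilon})),\\
|B(it)/A(it)|=t^{1/2}(1+O(t^{-\varepsilon})).
\end{gather*}
\end{itemize}

\begin{notation_remark}
We denote the upper half-plane by $\HH$, the indicator of a set $S$ by $\I_S$, and put $k_z=K(\cdot,z)$, $F^\#(z)=\overline{F(\bar z)}$. Positive constants $c,C$ may change from line to line and never depend on the large parameter $T$. The relation $f\asymp g$ means $cg\le f\le Cg$. We always take $\varepsilon<\min(\rho,1/2)$.
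\end{notation_remark}

\begin{theorem}\label{th:main}
If $K$ is regular of order $\rho$, then $\PP_K$-almost every configuration has excess
\[
\left\lfloor\frac{\rho+1}{2}\right\rfloor .
\]
\end{theorem}

\begin{remark}
Odd integers $\rho$ are critical: powers of $T$ cancel in the relevant integral, and its divergence is caused by fluctuations of size $\exp(c\sqrt{\log T})$. These values are covered by the theorem. They include the sine and the confluent hypergeometric kernels.
\end{remark}

Theorem~\ref{th:main} is deduced from several lemmata in Subsection~\ref{ss:deduction}.

\subsection{The Airy, Bessel and confluent hypergeometric kernels}

For $\Re s>-1/2$ put
\[
Z_s(x)=\frac{\Gamma(1+s)}{\Gamma(1+2\Re s)}\,{}_1F_1(\bar s;1+2\Re s;ix),\qquad
\CT(x)=\frac{e^{-ix}}{\sqrt{2\pi}}|x|^se^{\frac{i\pi s}{2}\sgn x}Z_s(x).
\]
Gorbunov~\cite[Theorem~1.1]{G25} showed that $\CT(xy)$ is the kernel of a unitary operator on $L_2(\R)$ which diagonalizes the confluent hypergeometric kernel of Borodin and Olshanski~\cite{BO}. Up to a gauge factor, the latter kernel is the third of the following three; the first two are the Airy and the Bessel kernels~\cite{TWa,TWb}, with $\nu>-1$:
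\begin{equation}\label{eq:three}
\begin{gathered}
\int_0^\infty\Ai(x+t)\Ai(y+t)\,dt,\qquad
\frac14\int_0^1J_\nu(\sqrt{xt})J_\nu(\sqrt{yt})\,dt,\\
\int_0^1\overline{\CT(xt)}\CT(yt)\,dt.
\end{gathered}
\end{equation}
The diagonalizing transforms turn Theorem~\ref{th:main} into statements about systems of special functions.

\begin{corollary}\label{cor:classical}
The following statements hold almost surely.
\begin{itemize}
\item The Bessel process has excess zero. The functions $t\mapsto J_\nu(\sqrt{xt})$, $x\in X$, are complete and minimal in $L_2[0,1]$.
\item The Airy process has excess one. For every $p\in X$ the functions $t\mapsto\Ai(x+t)$, $x\in X\setminus\{p\}$, are complete and minimal in $L_2(\R_+)$.
\item The confluent hypergeometric process has excess one for every $s$ with $\Re s>-1/2$. For every $p\in X$ the functions $t\mapsto\CT(xt)$, $x\in X\setminus\{p\}$, are complete and minimal in $L_2[0,1]$.
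\end{itemize}
\end{corollary}

The orders of these kernels are $1/2$, $3/2$ and $1$ respectively. This is checked in Appendix~\ref{app}.

\subsection{Model spaces}

Let $\Theta$ be a meromorphic inner function in $\HH$. Write $\Theta=E^\#/E$ with $E$ entire and free of zeros in $\overline\HH$, and take $w=|E|^{-2}$. Division by $E$ identifies $\cH$ with the model space $H^2\ominus\Theta H^2$, and $2\pi\lambda=|\Theta'|$. The first condition of the bulk type holds with no error term.

\begin{corollary}\label{cor:model}
If $|\Theta'(t)|\asymp|t|^{\rho-1}$ as $t\to\pm\infty$, then the determinantal process of the model space $H^2\ominus\Theta H^2$ has excess $\lfloor(\rho+1)/2\rfloor$ almost surely.
\end{corollary}

Such functions exist for every $\rho>0$, see Appendix~\ref{app}. Hence every non-negative integer is the excess of a determinantal process on the line.

\subsection{Related work}

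Completeness was proved by Lyons~\cite{L03} for discrete phase spaces, by Ghosh~\cite{Gh} for rigid processes, and in~\cite{BQS} in general. The minimality question is discussed in~\cite{B19,B26}. The proof of excess one in~\cite{B19} reduces the problem to the square integrability of a random product over the particles. Divergence is then established by a multiscale second moment argument. The same paper shows by a first moment argument that the excess is at most one for integrable kernels with $\int\lambda(t)(1+t^2)^{-1}dt<\infty$. We follow the first of these steps, the reduction to a random entire function. Our upper bound is sharper, which is needed already for the Bessel kernel, and our lower bound is obtained differently.

Recently Bourgade, Sodin and Zeitouni~\cite{BSZ} determined the Paley--Wiener excess of the $\mathrm{Sine}_\beta$ process; see~\cite{G26} for a simpler proof when $\sqrt{2/\beta}>1$ is not an integer. These results concern stationary processes and the Paley--Wiener space. Here the space varies and stationarity is not assumed. We do not treat discrete kernels or integrable kernels of higher rank.

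Two steps of our proof have analogues in~\cite{G25}. There a scaling limit is taken in the orthogonal polynomials themselves, and not only in their Christoffel--Darboux kernel. The limit is then placed in the Hardy space, where the tools available for the sine kernel apply. Our steps are a limit of characteristic polynomials and the standard embedding of $\cH$ in the Hardy space. The first produces an entire function vanishing on $X$, with no need to guess convergence factors. The second gives a harmonic field and, in the bulk case, its mean. For the circular unitary ensemble, the limit of the characteristic polynomial was constructed in~\cite{CNN}.

The additional ingredient is inequality~\eqref{eq:campbell} below, combined with optional stopping. It replaces the multiscale second moment argument. It was suggested by converse bounds in information theory~\cite{VH} and by size-biasing for branching random walks~\cite{L97}. Approximating a harmonic function by a dyadic martingale is a device of Makarov~\cite{Mak}.

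\section{Outline of proof}

From now on $K$ is regular of order $\rho$.

\subsection{The limit of characteristic polynomials}

For $z\in\HH$, a real function $f$ and an integer $q\ge1$ put
\[
\nu_z(dx)=\frac{|k_z(x)|^2w(x)}{K(z,z)}dx,\qquad
V_q(f)=\iint|f(x)-f(y)|^{2q}|K(x,y)|^2w(x)w(y)\,dx\,dy .
\]
The measure $\nu_z$ has mass one. For a finite set $S$ let $\pi_S(z)=\prod_{p\in S}(z-p)$.

\begin{proposition}\label{prop:G}
There is a random entire function $G$ with $G(i)=1$, whose zeros are simple and form a configuration $X$ with law $\PP_K$, and which has the following properties.
\begin{enumerate}
\item For $z\in\C$ and $\zeta\in\C\setminus\R$,
\begin{equation}\label{eq:ratio}
\E\left|\frac{G(z)}{G(\zeta)}\right|^2\le\left(1+\frac{|z-\zeta|}{|\Im\zeta|}\right)^2\frac{K(z,z)}{K(\zeta,\zeta)}.
\end{equation}
\item For $z\in\HH$ and a compact interval $I$,
\begin{equation}\label{eq:campbell}
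\E\sum_{p\in X\cap I}\frac{|G(z)|^2}{|z-p|^2Q_I(p)}\le K(z,z),\quad\text{where }
Q_I(p)=\int_I\frac{|G(t)|^2}{|t-p|^2}w(t)\,dt .
\end{equation}
\item For $z\in\HH$,
\begin{equation}\label{eq:mean}
\partial_z\,\E\log|G(z)|^2=\partial_z\log K(z,z)+\int\frac{\nu_z(dx)}{z-x}.
\end{equation}
\item Let $z,\zeta\in\HH$. Let $\Xi$ be the real or the imaginary part of $2(\log G(z)-\log G(\zeta))$, and $f(x)$ the same part of $2(\log(z-x)-\log(\zeta-x))$, with logarithms holomorphic in $\HH$. The cumulants $\kappa_m$, $m\ge2$, of $\Xi$ satisfy
\begin{equation}\label{eq:cum}
\begin{gathered}
\kappa_2=\tfrac12V_1(f),\qquad |\kappa_m|\le C_m\|f\|_\infty^{m-2}\kappa_2,\\
|\kappa_4|\le C\bigl(1+V_1(f)+V_2(f)+V_3(f)\bigr)^2 .
\end{gathered}
\end{equation}
\item There is $m_*$ such that, almost surely, $G/\pi_S\in\cH$ for every finite $S\subset X$ with $\#S\ge m_*$.
\end{enumerate}
\end{proposition}

Proposition~\ref{prop:G} is proved in Section~\ref{sec:G}. We measure the size of $G$ by the field
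\[
u(z)=\log\frac{|G(z)|^2}{\Im z\,K(z,z)},\qquad z\in\HH .
\]
Let $d$ be the hyperbolic distance, so that $|z-\bar\zeta|^2=4\Im z\,\Im\zeta\cosh^2(d(z,\zeta)/2)$. Inequality~\eqref{eq:ratio} gives
\begin{align}
\E e^{|u(z)-u(\zeta)|}&\le32e^{d(z,\zeta)}, && z,\zeta\in\HH,\label{eq:incr}\\
\E\bigl[e^{-u(\zeta)}|G(z)|^2\bigr]&\le25\,\Im\zeta\,K(z,z), && |z-\zeta|\le4\Im\zeta .\label{eq:first}
\end{align}

\subsection{Proof of Theorem~\ref{th:main} from the properties of $G$}\label{ss:deduction}

Along the imaginary axis the field behaves like a random walk without drift in the time $\log T$.

\begin{lemma}\label{lem:axis}
As $T\to\infty$,
\[
\E u(iT)=O(1),\qquad \Var u(iT)\asymp\log T,\qquad \E u(iT)^4=O(\log^2T).
\]
\end{lemma}

We prove this in Section~\ref{sec:kernel}. By the Borel--Cantelli lemma and the bound on the fourth moment,
\begin{equation}\label{eq:LLN}
u(i2^n)=o(n)\quad\text{almost surely}.
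\end{equation}
Let $Y=u(iT)-\E u(iT)$. H\"older's inequality gives $\E Y_+=\frac12\E|Y|\ge c\sqrt{\log T}$. The Paley--Zygmund inequality for $Y_+$ then yields, for large $T$,
\begin{equation}\label{eq:PZ}
\PP\bigl(u(iT)\ge c\sqrt{\log T}\bigr)\ge c .
\end{equation}

The excess is read off from the integrals
\[
\mathcal I_k=\int_\R\frac{|G(t)|^2w(t)}{(1+|t|)^{2k}}\,dt .
\]

\begin{lemma}\label{lem:criterion}
Almost surely the following holds for every finite $S\subset X$, with $k=\#S$. If $\mathcal I_k=\infty$, then $X\setminus S$ is a uniqueness set. If $\mathcal I_k<\infty$ and $k\ge1$, then $G/\pi_S\in\cH$.
\end{lemma}

\begin{lemma}\label{lem:01}
For each $k\ge0$, the event that deleting any $k$ particles leaves a uniqueness set has probability $0$ or $1$.
\end{lemma}

These two lemmata are proved in Section~\ref{sec:criterion}. The main estimate is the following one, proved in Section~\ref{sec:lower}.

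\begin{lemma}\label{lem:lower}
With probability tending to $1$ as $T\to\infty$,
\[
\int_T^{2T}|G(t)|^2w(t)\,dt\ge T^{\rho+1}\exp\bigl(u(iT)-(\log T)^{1/3}\bigr).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $2k>\rho+1$. By~\eqref{eq:first},
\[
\E\left[e^{-u(iT)}\int_{-T}^T|G|^2w\,dt\right]\le CT\int_{-T}^T\lambda\,dt\le CT^{\rho+1}.
\]
Markov's inequality, the Borel--Cantelli lemma and~\eqref{eq:LLN} show that almost surely $\int_{-T}^T|G|^2w\,dt\le T^{\rho+1+o(1)}$ along $T=2^n$. Hence $\mathcal I_k<\infty$. By Lemma~\ref{lem:criterion}, deleting $k$ particles never leaves a uniqueness set.

Let $2k\le\rho+1$. By~\eqref{eq:PZ} and Lemma~\ref{lem:lower}, the event $\int_T^{2T}|G|^2w\,dt\ge T^{\rho+1}$ has probability at least $c$ for all large $T$. With probability at least $c$ it therefore occurs for infinitely many $T=2^n$, and then $\mathcal I_k=\infty$. By Lemmata~\ref{lem:criterion} and~\ref{lem:01}, almost surely deleting any $k$ particles leaves a uniqueness set.
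\end{proof}

\subsection{Structure of the paper}

Section~\ref{sec:G} constructs $G$ from orthogonal polynomial ensembles. Section~\ref{sec:kernel} contains the deterministic estimates of the kernel and the proof of Lemma~\ref{lem:axis}. Section~\ref{sec:criterion} relates $G$ to uniqueness sets, and Section~\ref{sec:lower} gives the lower bound. Appendix~\ref{app} verifies the hypotheses in the examples.

\section{Construction of the function $G$}\label{sec:G}

We use two standard facts about de Branges spaces~\cite[Sections~19--23]{dB}. First, since $E$ has no real zeros,
\begin{equation}\label{eq:division}
F\in\cH,\ F(\zeta)=0\quad\Longrightarrow\quad F(z)/(z-\zeta)\in\cH .
\end{equation}
Second, there is a real $\alpha$ such that $W=A\cos\alpha+B\sin\alpha$ has only real simple zeros $t_1,t_2,\dots$ and the functions $W(z)/(z-t_j)$ form an orthogonal basis of $\cH$. There are infinitely many zeros because $\int\lambda\,dt=\infty$.

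Put $W_n(z)=W(z)/\prod_{j\le n}(z-t_j)$. The span $\cH_n$ of the first $n$ basis functions consists of the products of $W_n$ with polynomials of degree less than $n$. Its reproducing kernel $K_n$ satisfies $K_n(z,z)\le K(z,z)$ and converges to $K$ locally uniformly. Moreover, $K_n(\cdot,z)\to k_z$ in $L_2(w)$. The corresponding process $X_n$ is the $n$-point orthogonal polynomial ensemble with the weight $W_n^2w$. Define
\[
G_n(z)=\frac{W_n(z)}{W_n(i)}\prod_{x\in X_n}\frac{z-x}{i-x}.
\]

We begin with cumulants. Bounds of the first kind below go back to Soshnikov~\cite{So02}.

\begin{lemma}\label{lem:cum}
Let $f$ be real and bounded. The cumulants of $\sum_{x\in X_n}f(x)$ satisfy~\eqref{eq:cum} with $K_n$ in place of $K$ and with absolute constants.
\end{lemma}

\begin{proof}
Let $\Lambda(\tau)=\log\E\exp(\tau\sum f(x))$ and let $P_\tau$ be the orthogonal projection onto $e^{\tau f/2}\cH_n$. The exponentially tilted process is determinantal with the kernel $P_\tau$, so $\Lambda'=\Tr fP_\tau$. Put $M_0=P_\tau$ and $M_{j+1}=[f,M_j]$. The kernel of $M_j$ is $(f(x)-f(y))^jP_\tau(x,y)$. We have
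\[
M_0'=\tfrac12\bigl((1-P_\tau)fP_\tau+P_\tau f(1-P_\tau)\bigr)=\tfrac12[M_1,M_0],\qquad
M_j'=\tfrac12\sum_{l=0}^j\binom jl[M_{l+1},M_{j-l}].
\]
Thus $\Lambda''=-\frac12\Tr M_1^2$, which is the formula for $\kappa_2$. By induction, $\Lambda^{(m)}$ is a universal linear combination of traces $\Tr M_{j_1}\cdots M_{j_r}$ with $j_1+\dots+j_r=m$, in which at least two indices are positive. Set $\tau=0$. To bound $\kappa_m$, estimate two factors with positive indices by $\|M_j\|_{HS}\le(2\|f\|_\infty)^{j-1}\|M_1\|_{HS}$ and the others by $\|M_j\|\le(2\|f\|_\infty)^j$. To obtain the last bound for $\kappa_4$, estimate every factor with a positive index by its Hilbert--Schmidt norm.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:G}]
\emph{Finite ensembles.} Let $\phi_1,\dots,\phi_n$ be an orthonormal basis of $\cH_n$. For $Y=(y_1,\dots,y_{n-1})$ let $\Psi_Y(z)$ be the determinant of the values of this basis at $z,y_1,\dots,y_{n-1}$. It is a constant multiple of $W_n(z)\prod_j(z-y_j)$. Put $\sigma(dY)=\prod_jw(y_j)dy_j/(n-1)!$. Expanding the determinant and using the Andr\'eief identity, we get
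\begin{equation}\label{eq:heine}
\int\Psi_Y(z)\overline{\Psi_Y(\zeta)}\,\sigma(dY)=K_n(z,\zeta).
\end{equation}
The formula for the joint density of $X_n$ gives, for $\Phi\ge0$,
\[
\E\sum_{p\in X_n}\Phi(p,X_n\setminus\{p\})=\iint\Phi(p,Y)|\Psi_Y(p)|^2w(p)\,dp\,\sigma(dY).
\]
Take $\Phi(p,Y)=\I_I(p)|\Psi_Y(z)|^2/\int_I|\Psi_Y|^2w\,dt$. The integral over $p$ cancels the denominator, and~\eqref{eq:heine} applies. For $Y=X_n\setminus\{p\}$ the function $\Psi_Y(z)$ is proportional to $G_n(z)/(z-p)$. This proves~\eqref{eq:campbell} for $G_n$, $X_n$, $K_n$.

Now fix a non-real $\zeta$ and choose the basis so that $\phi_1,\dots,\phi_{n-1}$ vanish at $\zeta$. Then $\phi_n$ is the normalized reproducing kernel at $\zeta$, and
\[
\sigma_\zeta(dY)=|\Psi_Y(\zeta)|^2\sigma(dY)/K_n(\zeta,\zeta)
\]
is the determinantal measure of the span of $\phi_1,\dots,\phi_{n-1}$. Let $g(x)=(z-x)/(\zeta-x)$. The expectation of $\prod_{X_n}|g|^2$ is the Gram determinant of $g\phi_1,\dots,g\phi_n$. It does not exceed $\|g\|_\infty^2$ times the Gram determinant of the first $n-1$ of these functions. Therefore
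\[
\E\left|\frac{G_n(z)}{G_n(\zeta)}\right|^2\le\|g\|_\infty^2\int\left|\frac{\Psi_Y(z)}{\Psi_Y(\zeta)}\right|^2\sigma_\zeta(dY)=\|g\|_\infty^2\frac{K_n(z,z)}{K_n(\zeta,\zeta)},
\]
which gives~\eqref{eq:ratio} for $G_n$. Further, the intensity of $X_n$ is that of $\sigma_\zeta$ plus $|\phi_n|^2w$. Hence
\[
\E\frac{G_n'(\zeta)}{G_n(\zeta)}=\int\frac{\Psi_Y'(\zeta)}{\Psi_Y(\zeta)}\sigma_\zeta(dY)+\int\frac{|\phi_n(x)|^2w(x)}{\zeta-x}dx .
\]
By~\eqref{eq:heine} the first term is $\partial_\zeta\log K_n(\zeta,\zeta)$. This is~\eqref{eq:mean} for $G_n$.

\emph{The limit.} By~\eqref{eq:ratio} with $\zeta=i$, the functions $\E|G_n(z)|^2$ are locally bounded uniformly in $n$. The laws of $G_n$ are therefore tight in the space of entire functions. Passing to a subsequence and using Skorokhod's theorem, we may assume that $G_n\to G$ locally uniformly almost surely, with $G(i)=1$. The zeros of $G_n$ are $X_n$ and the points $t_j$, $j>n$, which leave every compact set. Since $K_n\to K$ locally in the trace norm, $X_n$ converges in law to $\PP_K$. By Hurwitz's theorem the zeros of $G$, counted with multiplicity, have the law $\PP_K$.

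Claims 1 and 2 follow from Fatou's lemma. Inequality~\eqref{eq:ratio}, used in both directions, bounds the exponential moments of $\log|G_n(z)|$ locally uniformly in $\HH$. The harmonic functions $\E\log|G_n|^2$ thus converge to $\E\log|G|^2$ together with their derivatives. This proves claim 3.

For claim 4 let $R(x)=(x-i)^{-1}$ and let $\Pi_n$ be the rank-one projection onto $K_n(\cdot,i)$. Multiplication by $R$ maps the functions of $\cH_n$ vanishing at $i$ into $\cH_n$. Hence $(1-K_n)RK_n=(1-K_n)R\Pi_n$, and these operators converge to $(1-K)RK$ in the Hilbert--Schmidt norm. The same is true for $\bar R$. Consequently $[R,K_n]\to[R,K]$ in this norm. The function $f$ of claim 4 is bounded and satisfies $|f(x)-f(y)|\le C_{z,\zeta}|R(x)-R(y)|$. Thus the integrals $V_q(f)$ for $K_n$ converge to those for $K$. The variable $\Xi$ is the limit of the sums $\sum_{X_n}f$ shifted by constants. By Lemma~\ref{lem:cum} all centered moments of these sums are bounded in $n$, so the cumulants converge and~\eqref{eq:cum} follows.

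Finally, take $m_*\ge1$ with $\int\lambda(t)(1+|t|)^{2-2m_*}dt<\infty$. By~\eqref{eq:ratio} and Fatou's lemma, almost surely
\[
\liminf_{n\to\infty}\int|G_n(t)|^2(1+|t|)^{-2m_*}w(t)\,dt<\infty .
\]
Given $S\subset X$ with $\#S\ge m_*$, choose $S_n\subset X_n$ converging to $S$. The functions $G_n/\pi_{S_n}\in\cH_n$ converge locally uniformly to $G/\pi_S$, and their norms are bounded along a subsequence. By weak compactness $G/\pi_S\in\cH$.
\end{proof}

\section{Estimates of the kernel and the proof of Lemma~\ref{lem:axis}}\label{sec:kernel}

Let $\gamma=0$ for the bulk type and $\gamma=1/2$ for the edge type. For large $T$ put
\[
\eta=T^{1-\rho},\qquad E_T=T^{\gamma/2}A-iT^{-\gamma/2}B,\qquad \Theta=E_T^\#/E_T .
\]
The function $E_T$ generates the same kernel as $E$. Division by $E_T$ maps $\cH$ onto the subspace $H^2\ominus\Theta H^2$ of the Hardy space, whose reproducing kernel we denote by $e_z$:
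\begin{equation}\label{eq:model}
k_z(t)=E_T(t)\overline{E_T(z)}e_z(t),\qquad
e_z(t)=\frac{1-\overline{\Theta(z)}\Theta(t)}{2\pi i(\bar z-t)},\qquad
e_z(z)=\frac{1-|\Theta(z)|^2}{4\pi\Im z}.
\end{equation}
On the real line write $E_T=|E_T|e^{-i\varphi}$, so that $\Theta=e^{2i\varphi}$. By regularity,
\begin{equation}\label{eq:local}
w|E_T|^2\asymp1,\qquad \lambda\asymp\eta^{-1},\qquad \varphi'=\frac{\pi\lambda}{w|E_T|^2}\asymp\eta^{-1}\qquad\text{on }[T/4,4T].
\end{equation}
Thus $\eta$ is the mean spacing of the particles near $T$. Introduce the rectangle
\[
\mathcal B=\{x+iy:\ T/2\le x\le3T,\ \eta/2\le y\le3T\}.
\]

\begin{lemma}\label{lem:local}
There are $c,C,\delta>0$ such that the following holds for large $T$.
\begin{enumerate}
\item If intervals $J,J'\subset[T/4,4T]$ have the same length $\ell\ge\eta$ and lie at distance at most $2\ell$, then $\iint_{J\times J'}|K(x,y)|^2w(x)w(y)\,dx\,dy\ge c$.
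\item We have $1-|\Theta(z)|^2\ge c$ for $z\in\mathcal B$ and for $z=iT$.
\item If $\Re z\in[T/4,4T]$ and $|\Im z|\le\delta\eta$, then $E_T(z)\ne0$ and $K(z,z)\le C|E_T(z)|^2/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:local}, for every real $\theta$ and every interval $J\subset[T/4,4T]$ with $|J|\ge\eta/2$,
\begin{equation}\label{eq:sin}
\int_J\sin^2(\varphi(t)-\theta)\,dt\ge c|J|.
\end{equation}
Claim 1 follows, because $|K(x,y)|^2w(x)w(y)\asymp\sin^2(\varphi(x)-\varphi(y))/(x-y)^2$.

Let $z=x+iy$. The identity $K(z,z)=\|k_z\|^2$ reads
\[
1-|\Theta(z)|^2=\frac y\pi\int\frac{|1-\overline{\Theta(z)}\Theta(t)|^2}{|t-z|^2}|E_T(t)|^2w(t)\,dt .
\]
The numerator is at least $\sin^2(\varphi(t)-\theta)$, where $2\theta=\arg\Theta(z)$. Restrict the integral to $J=[x,x+\min(y,T)]$ if $z\in\mathcal B$, and to $J=[T,2T]$ if $z=iT$. Then~\eqref{eq:sin} gives claim 2.

For $y>0$ the inequality $|K(x,z)|^2\le K(x,x)K(z,z)$ implies
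\[
(1-|\Theta(z)|)^2\le y\varphi'(x)(1-|\Theta(z)|^2).
\]
Hence $1-|\Theta(z)|\le Cy/\eta$ for $x\in[T/4,4T]$. This gives claim 3 in $\overline\HH$, and shows that $|\Theta(z)|\ge1/2$ when $y\le\delta\eta$ with $\delta$ small. For the lower half-plane use $|E_T(\bar z)|=|\Theta(z)E_T(z)|$ and $K(\bar z,\bar z)=K(z,z)$.
\end{proof}

\begin{lemma}\label{lem:V}
Let $T\ge2$ and let $f$ be an even Lipschitz function with
\[
|f'(x)|\le C(1+|x|)^{-1}\min(1,T^2/x^2).
\]
Then $V_q(f)\le C_q\log T$ for every $q\ge1$.
\end{lemma}

\begin{proof}
Let $\Delta_0=(-1,1)$ and $\Delta_j=\{2^{j-1}\le|x|<2^j\}$ for $j\ge1$. For both types,
\[
\int_{\Delta_j}A^2w\,dx\le C2^{(1-\gamma)j},\qquad \int_{\Delta_j}B^2w\,dx\le C2^{(1+\gamma)j}.
\]
Put $b_j=\min(1,T^24^{-j})$. For $x\in\Delta_j$, $y\in\Delta_l$ with $j\le l$ we have
\[
|f(x)-f(y)|\le C(1+l-j)\,b_j\min(1,2^{-l}|x-y|).
\]
Substituting~\eqref{eq:K}, we obtain
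\[
V_q(f)\le C_q\sum_{j\le l}(1+l-j)^{2q}\,b_j\,4^{-l}\,2^{j+l+\gamma(l-j)}\le C_q\sum_jb_j\le C_q\log T .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:axis}]
\emph{Fluctuations.} Up to a deterministic term, $u(iT)$ is the variable $\Xi$ of Proposition~\ref{prop:G} with $z=iT$, $\zeta=i$ and $f(x)=\log\frac{x^2+T^2}{x^2+1}$. Lemma~\ref{lem:V} and~\eqref{eq:cum} give $\kappa_2=O(\log T)$ and $\kappa_4=O(\log^2T)$. For a large dyadic $T'\le T/2$, the values of $f$ on $J=[T',5T'/4]$ and on $J'=[7T'/4,2T']$ differ by at least $c$. By Lemma~\ref{lem:local} at the scale $T'$, the square $J\times J'$ contributes at least $c$ to $V_1(f)$. Thus $\kappa_2\ge c\log T$. It remains to bound the mean.

\emph{The mean, bulk type.} Here $E_T=E$. Write
\[
\frac{e_z(x)}{x-z}=\frac{e_z(x)-e_z(z)}{x-z}+\frac{e_z(z)}{x-z}.
\]
The first term belongs to $H^2\ominus\Theta H^2$, and the second is orthogonal to $H^2$ in $L_2(\R)$. Pairing with $e_z$ gives $\int|e_z(x)|^2(x-z)^{-1}dx=e_z'(z)$. Together with~\eqref{eq:mean} and~\eqref{eq:model}, this yields
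\[
\partial_z\,\E\log\left|\frac{G(z)}{E(z)}\right|^2=\int\frac{|e_z(x)|^2}{e_z(z)}\,\frac{1-w(x)|E(x)|^2}{x-z}\,dx .
\]
For $z=iy$ with $y$ large, claim 2 of Lemma~\ref{lem:local} gives $|e_z(x)|^2/e_z(z)\le Cy/(x^2+y^2)$. The right-hand side is therefore $O(y^{-1-\varepsilon})$, and $\E\log|G(iy)/E(iy)|^2$ is bounded. By the same claim it differs from $\E u(iy)$ by $O(1)$.

\emph{The mean, edge type.} Formula~\eqref{eq:mean} gives
\begin{equation}\label{eq:drift}
y\frac d{dy}\E u(iy)=\int\frac{y^2-x^2}{y^2+x^2}\,\nu_{iy}(dx).
\end{equation}
The measure $\nu_{iy}$ is proportional to $|B(x)-\mu A(x)|^2w(x)(x^2+y^2)^{-1}dx$, where $\mu=B(iy)/A(iy)$. Let $\psi(t)$ be a continuous argument of $t^{1/4}A+it^{-1/4}B$. Differentiating, we find
\[
\psi'(t)=\frac{\pi\lambda}{w(t^{1/2}A^2+t^{-1/2}B^2)}+O(t^{-1})=\pi c_0t^{\rho-1}(1+O(t^{-\varepsilon})).
\]
Hence $e^{2i\psi}=(e^{2i\psi})'t^{1-\rho}/(2\pi ic_0)+O(t^{-\varepsilon})$. Integration by parts shows that $\int_1^tx^be^{2i\psi}dx=O(t^{b+1-\varepsilon})$ for $b=0,\pm1/2$. Expressing $A^2w$, $ABw$ and $B^2w$ through $\psi$, and using $|\mu|^2=y(1+O(y^{-\varepsilon}))$, we get for $t\ge0$
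\[
\int_{-\infty}^t|B-\mu A|^2w\,dx=\frac12\int_0^t(x^{1/2}+yx^{-1/2})\,dx+O\bigl((t+y)^{3/2-\varepsilon}\bigr).
\]
For $t<0$ the left-hand side is $O(y)$. Let $\chi(v)$ be either $1$ or $(1-v^2)/(1+v^2)$. The derivative of $\chi(x/y)/(x^2+y^2)$ is $O((|x|+y)^{-3})$, so another integration by parts gives
\[
\int\chi(x/y)\frac{|B-\mu A|^2w}{x^2+y^2}\,dx=\frac1{2\sqrt y}\left(\int_0^\infty\chi(v)\frac{v^{1/2}+v^{-1/2}}{v+v^{-1}}\frac{dv}v+O(y^{-\varepsilon})\right).
\]
The last integral is positive for the first choice of $\chi$. For the second it vanishes, by the substitution $v\mapsto1/v$. Thus~\eqref{eq:drift} is $O(y^{-\varepsilon})$, and $\E u(iy)$ is bounded.
\end{proof}

\section{Proof of Lemmata~\ref{lem:criterion} and~\ref{lem:01}}\label{sec:criterion}

\begin{proof}[Proof of Lemma~\ref{lem:criterion}]
Apply~\eqref{eq:ratio} to the ratio $G(i)/G(z)$. By Jensen's inequality,
\[
\E\bigl(K(z,z)/|G(z)|^2\bigr)^{1/4}\le C(1+|z|)^{1/2}|\Im z|^{-1/2}.
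\]
Hence, almost surely, $(K(z,z)/|G(z)|^2)^{1/4}(1+|z|)^{-4}$ is integrable over the plane. Suppose that a non-zero $F\in\cH$ vanishes on $X\setminus S$. The function $\Phi=F\pi_S/G$ is entire, and $|F(z)|^2\le\|F\|^2K(z,z)$. So $|\Phi|^{1/2}(1+|z|)^{-4-k/2}$ is integrable. Since $|\Phi|^{1/2}$ is subharmonic, $\Phi$ grows at most polynomially and is a non-zero polynomial. Then $|F(t)|\ge c|G(t)||t|^{-k}$ for large $|t|$, and $\mathcal I_k<\infty$. This proves the first claim.

For the second, we first show that a function $F=(z-p)F_1$ with $F_1\in\cH$ belongs to $\cH$ if
\begin{equation}\label{eq:lift}
F\in L_2(w)\quad\text{and}\quad|F(\zeta)|^2/K(\zeta,\zeta)\to0\ \text{ along }\zeta=i2^n .
\end{equation}
Put $r_\zeta=F(\zeta)k_\zeta/K(\zeta,\zeta)$. By~\eqref{eq:division},
\[
\frac{F-r_\zeta}{z-\zeta}=F_1+\frac{(\zeta-p)F_1-r_\zeta}{z-\zeta}\in\cH .
\]
We have $\|r_\zeta\|\to0$ by~\eqref{eq:lift}, while $\zeta/(\zeta-t)$ is bounded by $1$ on $\R$ and tends to $1$. Hence $\zeta(F-r_\zeta)/(\zeta-z)\to F$ in $L_2(w)$, and $F\in\cH$.

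Now let $k\ge1$ and $\mathcal I_k<\infty$. For every finite $S'$ with $S\subset S'\subset X$, the function $F=G/\pi_{S'}$ lies in $L_2(w)$. It also satisfies $|F(iy)|^2/K(iy,iy)\le y^{-1}e^{u(iy)}$ for $y\ge1$. So~\eqref{eq:lift} holds by~\eqref{eq:LLN}. If $\#S'\ge m_*$, then $F\in\cH$ by claim 5 of Proposition~\ref{prop:G}. Removing the points of $S'\setminus S$ one at a time, we obtain $G/\pi_S\in\cH$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:01}]
If $F\in\cH$ vanishes at $p$, then $F(z)(z-p')/(z-p)\in\cH$ by~\eqref{eq:division}. So moving finitely many points of a set to new distinct positions does not affect the uniqueness property. The event in question is Borel, since completeness is expressed by limits of distances to finite spans of kernels. For every $L\ge1$ it depends only on $X\setminus[-L,L]$ and on the number $\#(X\cap[-L,L])$.

That number is almost surely a function of $X\setminus[-L,L]$, by the rigidity argument of Ghosh and Peres~\cite{GP}; see also~\cite{B16}. Indeed, let
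\[
f_T(x)=\min\bigl(1,\,(1-\log(|x|/L)/\log T)_+\bigr).
\]
This function has compact support and equals $1$ on $[-L,L]$. By Lemma~\ref{lem:V},
\[
\Var\sum_{x\in X}f_T(x)=\tfrac12V_1(f_T)\le C\log(LT)/\log^2T\to0 .
\]
Hence $\#(X\cap[-L,L])$ is the limit in $L_2$ of $\E\sum_Xf_T-\sum_{X\setminus[-L,L]}f_T$.

Our event thus coincides with a tail event up to a null set. The tail $\sigma$-algebra of a determinantal process with a self-adjoint kernel is trivial~\cite{BQS,OO}.
\end{proof}

\section{The lower bound}\label{sec:lower}

Inequality~\eqref{eq:campbell} says that $Q_I(p)$ is large for almost all particles $p\in I$. It does not say at what distance from $p$ the integral is concentrated. We shall find a particle around which the field $u$ is low on all small scales. For that particle, the mass has to lie at a distance almost as large as $T$.

Throughout this section ``with high probability'' means with probability tending to $1$ as $T\to\infty$. Put
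\[
I=[T,2T],\qquad D=\log T,\qquad a=D^{1/10},\qquad j_0=\lceil D^{1/4}\rceil,\qquad r=2^{-j_0}T .
\]
Dyadic subintervals of $I$ of generation $j$ have length $2^{-j}T$. Let $j_1$ be the last generation for which this length is at least $D\eta$. Then $2^{j_1}\asymp T^\rho/D$ and $j_0<j_1\le CD$. For an interval $J$ with centre $x$, let $z_J=x+i|J|$ and let $3J$ be the concentric interval of length $3|J|$. We write $\av{\cdot}$ for the average over $I$ and $\|\cdot\|_q$ for the $L_q$ norm of a random variable.

\subsection{A dyadic martingale}

The function
\[
h(z)=\log|G(z)/E_T(z)|^2-\log|G(z_I)/E_T(z_I)|^2
\]
is harmonic in $\HH$. By~\eqref{eq:model} and claim 2 of Lemma~\ref{lem:local},
\begin{equation}\label{eq:hu}
|h(z)-u(z)+u(z_I)|\le C,\qquad z\in\mathcal B .
\end{equation}
Hence~\eqref{eq:incr} gives, for every $q\ge1$,
\begin{equation}\label{eq:hmom}
\|h(z)-h(\zeta)\|_q\le C_q(1+d(z,\zeta)),\qquad z,\zeta\in\mathcal B .
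\end{equation}
The interior gradient estimate on the disc of radius $y/4$ about $x+iy$ now yields $\|\nabla h(x+iy)\|_q\le C_q/y$ for $x\in I$ and $\eta\le y\le T$.

For a dyadic interval $J$ of generation at most $j_1$ put
\[
m_J=\frac1{|J|}\int_Jh(x+i\eta)\,dx .
\]
We claim that
\begin{equation}\label{eq:bloch}
\|m_J-h(z_J)\|_q\le C_q .
\end{equation}
Indeed, let $M(y)$ be the average of $h(\cdot+iy)$ over $J$. By harmonicity, $|J|M''(y)$ is the difference of the values of $\partial_xh(\cdot+iy)$ at the two ends of $J$. So $\|M''(y)\|_q\le C_q/(y|J|)$. Also $\|M'(|J|)\|_q\le C_q/|J|$ and $\|M(|J|)-h(z_J)\|_q\le C_q$. It remains to use Taylor's formula
\[
M(\eta)=M(|J|)-(|J|-\eta)M'(|J|)+\int_\eta^{|J|}(y-\eta)M''(y)\,dy .
\]

Let $m_j(x)=m_J$, where $J$ is the interval of generation $j$ containing $x$. For each realization of $G$, the sequence $(m_j)$ is a martingale on the probability space $(I,dx/T)$. By~\eqref{eq:hmom} and~\eqref{eq:bloch}, $\E m_0^2\le C$ and $\E\av{m_{j_1}^2}\le CD^2$. Thus, with high probability,
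\begin{equation}\label{eq:mbounds}
|m_0|\le a,\qquad\av{m_{j_1}^2}\le D^3 .
\end{equation}

\begin{lemma}\label{lem:spread}
With high probability $\av{|m_{j_0}|}\ge13a$.
\end{lemma}

\begin{proof}
Put $H=\av{|h(\cdot+ir)|}$. By~\eqref{eq:hmom} and~\eqref{eq:bloch}, $\E\bigl|H-\av{|m_{j_0}|}\bigr|\le C$. Consider the rectangle $(T,2T)\times(r,2T)$. Let $H'$ be the integral of $|h|/T$ over its top and its two vertical sides. By~\eqref{eq:hmom}, $\E H'\le C$. Since $a\to\infty$, it suffices to prove that $\PP(H+H'\le15a)\to0$.

Let $\omega$ be the harmonic measure of the rectangle at $z_I$. Its density is at most $C/T$ everywhere. It is at least $c/T$ on $I'+ir$, where $I'$ is the middle half of $I$. Let $v$ be the harmonic conjugate of $h$ with $v(z_I)=0$. Kolmogorov's weak type inequality~\cite[Chapter~III]{Ga}, transferred to the rectangle by a conformal map, gives
\[
\omega(|v|>\xi)\le\frac C\xi\int|h|\,d\omega\le\frac C\xi(H+H'),\qquad\xi>0 .
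\]
So there is a constant $C_1$ such that $H+H'\le15a$ implies $|v(x+ir)|\le C_1a$ on at least half of $I'$. By Fubini's theorem,
\begin{equation}\label{eq:anti}
\PP(H+H'\le15a)\le2\sup_{x_0\in I'}\PP\bigl(|v(x_0+ir)|\le C_1a\bigr).
\end{equation}

Up to a deterministic term, $v(x_0+ir)$ is the variable $\Xi$ of Proposition~\ref{prop:G} with
\[
f(x)=2\arg(x_0+ir-x)-2\arg(z_I-x),\qquad\|f\|_\infty\le2\pi .
\]
For each dyadic $\ell\in[10r,T/100]$, the values of $f$ on $x_0+[-2\ell,-\ell]$ and on $x_0+[\ell,2\ell]$ differ by at least $1$. Claim 1 of Lemma~\ref{lem:local}, summed over $\ell$, gives $\kappa_2\ge cj_0$. By~\eqref{eq:cum}, $\kappa_m/\kappa_2^{m/2}\to0$ for every $m\ge3$, uniformly in $x_0$. Therefore $(\Xi-\E\Xi)/\sqrt{\kappa_2}$ converges in law to the standard Gaussian for any choice of $x_0=x_0(T)$. Since $a=o(\sqrt{j_0})$, the right-hand side of~\eqref{eq:anti} tends to zero.
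\end{proof}

\begin{lemma}\label{lem:stay}
Let $\mathcal S$ be the set of $x\in I$ such that $m_j(x)<-5a$ for all $j_0\le j\le j_1$. With high probability $\av{\I_{\mathcal S}}\ge D^{-3}$.
\end{lemma}

\begin{proof}
Assume~\eqref{eq:mbounds} and the conclusion of Lemma~\ref{lem:spread}. The negative part of $m_{j_0}$ has average $(\av{|m_{j_0}|}-m_0)/2\ge6a$. So for $\mathcal S_0=\{m_{j_0}<-5a\}$ we have $\av{(m_{j_0}+5a)\I_{\mathcal S_0}}\le-a$. Let $\tau(x)$ be the first $j\in[j_0,j_1]$ with $m_j(x)\ge-5a$, and let $\tau(x)=j_1$ if there is none. By optional stopping and the Cauchy--Schwarz inequality,
\[
-a\ge\av{(m_\tau+5a)\I_{\mathcal S_0}}\ge\av{m_{j_1}\I_{\mathcal S}}\ge-D^{3/2}\av{\I_{\mathcal S}}^{1/2}.
\]
As $a\ge1$, the claim follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lower}}

\emph{Local integrals.} For $J$ of generation between $j_0$ and $j_1$ put
\[
N_J=\frac\eta{|J|^2}e^{-u(z_J)}\int_{3J}|G|^2w\,dt .
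\]
By~\eqref{eq:first} and~\eqref{eq:local}, $\E N_J\le C$. For $J$ of generation $j_1$ put also
\[
N_J'=\eta e^{-u(z_J)}\max_{p\in X\cap J}\int_{3J}\frac{|G(t)|^2}{|t-p|^2}w(t)\,dt,
\]
with $N'_J=0$ if $J$ contains no particle. By claim 3 of Lemma~\ref{lem:local}, the function $g=G/E_T$ is holomorphic in the $\delta\eta$-neighbourhood $\mathcal N$ of $3J$. For $p\in X\cap J$ and $t\in3J$, Cauchy's estimate gives
\[
\frac{|G(t)|^2}{|t-p|^2}w(t)\le C\max_{3J}|g'|^2\le C\eta^{-4}\iint_{\mathcal N}|g|^2\,dx\,dy .
\]
The area of $\mathcal N$ is at most $C|J|\eta$. By~\eqref{eq:first} and the same claim, $\E[e^{-u(z_J)}|g(z)|^2]\le C|J|/\eta$ in $\mathcal N$. Hence $\E N_J'\le C(|J|/\eta)^3\le CD^3$.

\emph{Bad intervals.} Call an interval $J$ of generation $j\in[j_0,j_1]$ \emph{bad} if one of the following holds:
\begin{itemize}
\item $u(z_J)-u(z_I)>m_J+a$;
\item $N_J>e^a$;
\item $j=j_1$, and either $N_J'>e^a$ or $X\cap J=\varnothing$.
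\end{itemize}
Each of these events has probability $O(D^{-6})$. For the first, use~\eqref{eq:hu} and~\eqref{eq:bloch} with $q=60$. For $N_J$ and $N_J'$, use Markov's inequality. Finally,
\[
\PP(X\cap J=\varnothing)=\det(1-\I_JK\I_J)\le\exp\Bigl(-\int_J\lambda\,dt\Bigr)\le e^{-cD}.
\]
There are $O(D)$ generations. Therefore, with high probability, the union of all bad intervals has measure at most $D^{-4}T$.

\emph{Weak particles.} Call a particle $p\in I$ \emph{weak} if $\eta Q_I(p)\le e^{u(z_I)-a}$. We have $|G(z_I)|^2=Te^{u(z_I)}K(z_I,z_I)$ and $|z_I-p|^2\le2T^2$. So~\eqref{eq:campbell} gives
\[
\E\sum_{p\in X\cap I}\frac{e^{u(z_I)}}{Q_I(p)}\le2T .
\]
Each weak particle contributes at least $\eta e^a$ to the sum. Thus the expected number of weak particles is at most $2T^\rho e^{-a}$. With high probability there are at most $T^\rho e^{-a/2}$ of them.

\emph{Conclusion.} The set $\mathcal S$ is a union of intervals of generation $j_1$. By Lemma~\ref{lem:stay}, with high probability at least
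\[
(D^{-3}-D^{-4})2^{j_1}\ge cT^\rho D^{-4}
\]
of them are contained in no bad interval. Each of these contains a particle, and $cD^{-4}>e^{-a/2}$ for large $T$. So one of them contains a particle $p$ that is not weak. Let $J_j\ni p$, $j_0\le j\le j_1$, be this interval and its ancestors. None of them is bad and $m_{J_j}<-5a$, whence
\[
u(z_{J_j})\le u(z_I)-4a .
\]

Split the set $|t-p|\le r$ into the interval $|t-p|\le|J_{j_1}|$ and the shells $|J_j|/2<|t-p|\le|J_j|$, $j_0\le j<j_1$. These are contained in $3J_{j_1}$ and $3J_j$ respectively. Therefore, for large $T$,
\begin{align*}
\eta\int_{|t-p|\le r}\frac{|G(t)|^2}{|t-p|^2}w(t)\,dt
&\le N'_{J_{j_1}}e^{u(z_{J_{j_1}})}+4\sum_{j_0\le j<j_1}N_{J_j}e^{u(z_{J_j})}\\
&\le CDe^{u(z_I)-3a}\le\tfrac12e^{u(z_I)-a}.
\end{align*}
Since $p$ is not weak, the part of $\eta Q_I(p)$ coming from $|t-p|>r$ is at least $\frac12e^{u(z_I)-a}$. It follows that
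\[
\int_I|G|^2w\,dt\ge\frac{r^2}{2\eta}e^{u(z_I)-a}=\tfrac12\,4^{-j_0}T^{\rho+1}e^{u(z_I)-a}.
\]
By~\eqref{eq:incr}, $u(z_I)\ge u(iT)-a$ with high probability. Both $j_0$ and $a$ are $o(D^{1/3})$, so Lemma~\ref{lem:lower} follows.\qed

\appendix
\section{Verification of regularity in the examples}\label{app}

\begin{proof}[Proof of Corollary~\ref{cor:classical}]
The three kernels in~\eqref{eq:three} are orthogonal projections. Below we write each of them, up to a gauge factor, as $\sqrt{w(x)w(y)}K(x,y)$ with $K$ of the form~\eqref{eq:K}. The projection property then gives the isometric embedding $\cH\subset L_2(w)$. Continuing~\eqref{eq:three} analytically expresses $K(z,z)$ as the squared norm of a non-zero function, so $K(z,z)>0$. We use the standard large argument expansions from~\cite[9.2, 10.4, 13.5]{AS}.

\emph{The Bessel kernel.} Take $w(t)=t^\nu\I_{\R_+}(t)$ and
\[
A(t)=\sqrt{\pi/2}\,t^{-\nu/2}J_\nu(\sqrt t),\qquad B(t)=\sqrt{\pi/2}\,t^{(1-\nu)/2}J_{\nu+1}(\sqrt t).
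\]
As $t\to+\infty$,
\begin{gather*}
w(t^{1/2}A^2+t^{-1/2}B^2)=\tfrac\pi2\sqrt t\,(J_\nu^2+J_{\nu+1}^2)(\sqrt t)=1+O(t^{-1/2}),\\
\lambda(t)=\tfrac14(J_\nu^2-J_{\nu-1}J_{\nu+1})(\sqrt t)=\frac{1+O(t^{-1/2})}{2\pi\sqrt t}.
\end{gather*}
Also $|J_{\nu+1}(\sqrt{it})/J_\nu(\sqrt{it})|=1+O(t^{-1/2})$. The kernel is of edge type with $\rho=1/2$.

\emph{The Airy kernel.} After the reflection $t=-x$, take $w=1$, $A(t)=\sqrt\pi\Ai(-t)$ and $B(t)=\sqrt\pi\Ai'(-t)$. These functions decay superexponentially on $\R_-$, and so does $\lambda(t)=\Ai'(-t)^2+t\Ai(-t)^2$. As $t\to+\infty$, each of
\[
t^{1/2}A^2+t^{-1/2}B^2,\qquad\pi t^{-1/2}\lambda(t),\qquad t^{-1/2}|\Ai'(-it)/\Ai(-it)|
\]
equals $1+O(t^{-3/2})$. The kernel is of edge type with $\rho=3/2$.

\emph{The confluent hypergeometric kernel.} Take $w(t)=|t|^{2\Re s}e^{-\pi\Im s\sgn t}$ and $E(z)=e^{-iz/2}Z_s(z)$. With this choice, \cite[Theorem~1.1]{G25} identifies $\sqrt{w(x)w(y)}K(x,y)$ with the third kernel in~\eqref{eq:three} up to a gauge factor. By~\cite[Lemma~4.1]{G25},
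\[
w(t)|E(t)|^2=2\pi|\CT(t)|^2=1+O(|t|^{-1}).
\]
Hence $\lambda(t)=\int_0^1|\CT(tx)|^2dx\to1/(2\pi)$ as $t\to\pm\infty$. The kernel is of bulk type with $\rho=1$.

Theorem~\ref{th:main} now gives the three values of the excess. By~\eqref{eq:three}, each system in the corollary has the Gram matrix of the kernels $k_x$, up to non-zero scalar factors and complex conjugation. As $x$ runs over the whole phase space, these functions span the respective $L_2$ space, because the Hankel transform, the Airy transform and $\CT$ are unitary. So completeness and minimality pass from the kernels to these systems.
\end{proof}

Finally, we give examples for Corollary~\ref{cor:model}. Let $\Theta$ be the Blaschke product with the zeros $\pm n^{1/\rho}+in^{1/\rho-1}$, $n\ge1$. The Blaschke condition holds because $\sum n^{-1-1/\rho}<\infty$. The modulus $|\Theta'(t)|$ is the sum of $2\Im z/|t-z|^2$ over the zeros $z$. For large $|t|$, the zeros with $\Re z/t\in[1/2,2]$ have both spacing and height comparable to $|t|^{1-\rho}$. Their contribution is therefore comparable to $|t|^{\rho-1}$. The remaining zeros contribute $O(1/|t|)$. Thus $|\Theta'(t)|\asymp|t|^{\rho-1}$.

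\end{document}
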